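\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Do any two radii suffice?\\[1ex]
\large Delsarte's conjecture in Euclidean, hyperbolic and Damek--Ricci spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Delsarte showed in 1958 that a continuous function on $\R^n$, $n\ge2$, which has the spherical mean value property for two radii is harmonic, unless the ratio of the radii lies in a finite exceptional set. He conjectured that there are no exceptions. This was known for $n=3$ and, very recently, for $n=2$.

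We prove the conjecture in every dimension, for balls as well as for spheres. We then show that any two distinct spheres also suffice in every noncompact rank one symmetric space and in every Damek--Ricci space.

The main step is a monotonicity theorem suggested by the question of where to stand when playing darts: if $\phi$ is the characteristic function of a coordinate of a uniform point on the sphere, then $(|\phi(rz)|^2-1)/r^2$ is nondecreasing in $r>0$ for every complex $z$.

\medskip\noindent
MSC 2020 \emph{subject classifications.} Primary 31B05; secondary 33C10, 43A85, 60E10.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The model and the main results}

We borrow the language of Franz\'en, Steif and W\"astlund \cite{FSW}.

\begin{definition}
A \textbf{dart} is a random vector $X$ in $\R^n$. Thrown from distance $r>0$ and aimed at $a$, it lands at $a+rX$. The \textbf{spherical dart} is uniform on the unit sphere.
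\end{definition}

\begin{definition}
Let $X$ be a bounded dart. A continuous function $f:\R^n\to\R$ is \textbf{fair at distance} $r$ if
\[
Ef(a+rX)=f(a)\qquad\text{for all }a\in\R^n .
\]
No growth condition is placed on $f$. Unless we say otherwise, the dart is the spherical one.
\end{definition}

Harmonic functions are fair at every distance.

\medskip\noindent
{\bf Question:} Must a function which is fair at two different distances be harmonic?

\medskip
On the line the answer is no, since $\cos x$ is fair at distances $2\pi$ and $4\pi$. To see what is at stake in higher dimensions, let $B_\nu$, for $\nu>-1/2$, have density proportional to $(1-b^2)^{\nu-1/2}$ on $(-1,1)$. Its characteristic function is the entire function
\[
j_\nu(z):=E\cos(zB_\nu)=\Gamma(\nu+1)(z/2)^{-\nu}J_\nu(z).
\]
A coordinate of the spherical dart has the law of $B_\nu$ with $\nu=n/2-1$. So if $z=\omega-ic$ and $f(x)=e^{cx_1}\cos(\omega x_1)$, then
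\begin{equation}\label{eq:test}
Ef(a+rX)=\re\big(e^{iza_1}j_\nu(rz)\big).
\end{equation}
Being entire of order $1/2$ in the variable $z^2$, the function $j_\nu(z)-1$ has infinitely many zeros. Each nonzero one gives a nonharmonic function which is fair at distance $1$. Thus one distance is never enough, and two distances will fail if two such zeros lie on a common ray.

Delsarte \cite{D} (see also Delsarte and Lions \cite{DL}) proved that this is the only obstruction and that, for each $n\ge2$, it occurs for at most finitely many ratios $r_1/r_2$. He showed that it never occurs for $n=3$ and conjectured the same for all $n\geq 2$; see the surveys \cite{Z,NV}. The planar case is Zalcman's Problem 2.45 in \cite{HL}, and it has just been settled by Guo, Hu and Yin \cite{GHY} by means of estimates for Hankel functions. As far as we know, every $n\ge4$ has remained open.

\begin{theorem}\label{thm:flat}
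Let $n\ge2$. A continuous function on $\R^n$ which is fair at two different distances is harmonic. The same is true for the dart which is uniform on the unit ball and, more generally, for the dart on the unit ball with density proportional to $(1-|x|^2)^\gamma$, $\gamma>-1$.
\end{theorem}

The question also makes sense on a Riemannian manifold. There we call $f$ fair at distance $r$ if its average over each geodesic sphere of radius $r$ equals its value at the center.

\begin{definition}
By a \textbf{curved space} we mean a real hyperbolic space $\HH^n$, $n\ge2$, or a Damek--Ricci space \cite{DR}.
\end{definition}

These include all rank one symmetric spaces of noncompact type. Together with the Euclidean spaces, they are exactly the noncompact simply connected homogeneous harmonic manifolds \cite{Heb}. Two-radius theorems were obtained for symmetric spaces by Berenstein and Zalcman \cite{BZ}, and for Damek--Ricci and general noncompact harmonic spaces by Peyerimhoff and Samiou \cite{PS1,PS2}. In \cite{PS2}, for each $r_1$, a countable set of radii $r_2$ has to be left out. We show that in a curved space only $r_2=r_1$ has to be left out.

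\begin{theorem}\label{thm:curved}
A continuous function on a curved space which is fair at two different distances is harmonic.
\end{theorem}

Our starting point is the way \eqref{eq:test} is used in \cite[Sections 5 and 6]{FSW}. A player can remove the phase of $j_\nu(rz)$ by adjusting her aim. What matters in that paper is therefore the \emph{modulus} of the characteristic function along a ray, and whether it is monotone in the distance. We likewise discard the phase, and try to show that even the weaker equation $|j_\nu(rz)|=1$ has at most one solution $r>0$.

As is pointed out in \cite{FSW} for the arcsine, uniform and semicircle laws ($\nu=0,\frac12,1$), the modulus itself is not monotone. However, monotonicity appears after a normalization, and then it holds on every complex ray. The following is proved in Section \ref{sec:flat}.

\begin{theorem}\label{thm:bessel}
For every $\nu\ge0$ and every $z\in\CC$, the function
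\[
r\mapsto\frac{|j_\nu(rz)|^2-1}{r^2}
\]
is nondecreasing on $(0,\infty)$.
\end{theorem}

In a curved space there are no dilations. The role of $j_\nu(rz)$ is taken by the radial solution $\phi_\mu(r)$ of $\Delta\phi+\mu\phi=0$ with $\phi_\mu(0)=1$. The role of $r^2$ is taken by the radial solution $G(r)$ of $\Delta G=1$ with $G(0)=0$. The next two results are proved in Sections \ref{sec:curved} and \ref{sec:plane}.

\begin{theorem}\label{thm:mono}
In a curved space of dimension at least $3$, the function
\[
r\mapsto\frac{|\phi_\mu(r)|^2-1}{G(r)}
\]
is nondecreasing on $(0,\infty)$ for every $\mu\in\CC$.
\end{theorem}

We do not know whether this monotonicity holds in the hyperbolic plane. There a direct estimate gives what is needed for Theorem \ref{thm:curved}.

\begin{proposition}\label{prop:plane}
In $\HH^2$, for every $\mu\ne0$, the equation $\phi_\mu(r)=1$ has at most one solution $r>0$.
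\end{proposition}

After an example, we collect the background in Section \ref{sec:back}, where we also deduce Theorems \ref{thm:flat} and \ref{thm:curved} from the last three statements. Section \ref{sec:q} contains some open questions.

\subsection{What happens in three dimensions?}

In $\R^3$ we have $j_{1/2}(z)=\sin z/z$. For $z=x+iy$ with $|z|=1$,
\[
\frac{|j_{1/2}(rz)|^2-1}{r^2}=\frac{\sinh^2(yr)-y^2r^2}{r^4}+\frac{\sin^2(xr)-x^2r^2}{r^4}.
\]
Taking the squared modulus has separated growth from oscillation. The first term is a power series with nonnegative coefficients. The second is nondecreasing by Lemma \ref{lem:unimodal} below, because $(\sin t/t)^2$ is the characteristic function of a triangular density.

The same separation takes place in general. Although the eigenvalue of $\phi_\mu$ is complex, $|\phi_\mu|^2$ behaves like a positive mixture of eigenfunctions with \emph{real} eigenvalues.

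\section{Background, notation and a reduction}\label{sec:back}

\subsection{Radial functions}

Let $M$ be $\R^n$ or a curved space of dimension $n$, and fix a point $o$. The sphere of radius $r$ has area proportional to $A(r)$, where $A(r)=r^{n-1}$ in $\R^n$. In a curved space, after a rescaling of the metric,
\begin{equation}\label{eq:A}
A(r)=\sinh^{n-1}r\,\cosh^kr ,
\end{equation}
with $k=0$ for $\HH^n$ and $1\le k\le n-3$ for a Damek--Ricci space. We write
\[
H=\frac{A'}{A},\qquad V(r)=\int_0^rA,\qquad G(r)=\int_0^r\frac VA,\qquad \rho=\frac12\lim_{r\to\infty}H(r).
\]
On radial functions $\Delta F=F''+HF'$. Thus $\Delta G=1$ and
\begin{equation}\label{eq:ode}
\phi_\mu''+H\phi_\mu'+\mu\phi_\mu=0,\qquad\phi_\mu(0)=1,\qquad\phi_\mu'(0)=0 .
\end{equation}
The function $\phi_\mu(r)$ is real analytic in $r$ and entire in $\mu$, and $\phi_\mu=1-\mu G+O(\mu^2)$ as $\mu\to0$. These definitions also make sense for $A(r)=r^{2\nu+1}$. In that case $\phi_{z^2}(r)=j_\nu(rz)$ and $G$ is a positive multiple of $r^2$.

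\begin{lemma}\label{lem:once}
If $\mu\neq0$ and $(|\phi_\mu|^2-1)/G$ is nondecreasing, then $|\phi_\mu(r)|=1$ for at most one $r>0$.
\end{lemma}

\begin{proof}
Otherwise $|\phi_\mu|^2=1$ on an interval, and hence everywhere by analyticity. Then $0=\Delta|\phi_\mu|^2=2|\phi_\mu'|^2-2\re\mu$. Letting $r\to0$ gives $\re\mu=0$. Hence $\phi_\mu'\equiv0$, and so $\mu=0$.
\end{proof}

Let $\mathcal R$ be the space of compactly supported distributions on $M$ which are radial about $o$. For $T\in\mathcal R$ put $\hat T(\mu)=\langle T,\phi_\mu\rangle$. We use the following facts. They are proved in \cite[Sections 2 and 3]{PS2} for all noncompact simply connected harmonic manifolds.

\begin{enumerate}
\item[(F1)] $\mathcal R$ is a commutative algebra under convolution, and $\widehat{S*T}=\hat S\hat T$. It acts on smooth functions by convolution, and this action commutes with $\Delta$ and with averaging over the spheres about $o$.
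\item[(F2)] The map sending $T$ to the function $\lambda\mapsto\hat T(\lambda^2+\rho^2)$ is a bijection from $\mathcal R$ onto the even entire functions of exponential type which are polynomially bounded on $\R$.
\item[(F3)] There is a linear bijection $\mathsf a$ from the even smooth functions on $\R$ onto the radial smooth functions on $M$ such that $T*\mathsf a(u)=\mathsf a(T_0*u)$. Here $T_0$ is the compactly supported distribution on $\R$ with Fourier transform $\hat T(\lambda^2+\rho^2)$.
\end{enumerate}

\subsection{From fair functions to eigenfunctions}

The next proposition is the known part of the two-radius theorem \cite{DL,PS2}. We include its short proof.

\begin{proposition}\label{prop:reduce}
Let $m_1,m_2\in\mathcal R$ be probability measures different from $\delta_o$, and suppose that $\mu=0$ is the only solution of $\hat m_1(\mu)=\hat m_2(\mu)=1$. Then every continuous $f$ with $m_1*f=m_2*f=f$ is harmonic.
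\end{proposition}

\begin{proof}
By convolving with a smooth radial approximate identity, we may assume that $f$ is smooth. The two functions $(1-\hat m_i(\mu))/\mu$ are entire and take the values $\int G\,dm_i>0$ at $\mu=0$. So they have no common zero. By (F2) they equal $\hat S_i$ for some $S_i\in\mathcal R$, and $\Delta S_i=m_i-\delta_o$. Hence $S_i*\Delta f=0$.

Write the spherical average of $\Delta f$ about $o$ as $\mathsf a(u)$. By (F1) and (F3), $u$ solves two convolution equations on $\R$ which have no common exponential solution. By Schwartz's theorem \cite{S}, every nonzero closed translation invariant subspace of $C^\infty(\R)$ contains an exponential. Therefore $u=0$ and $\Delta f(o)=0$. Since $M$ is homogeneous, the same holds at every point.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:flat} and \ref{thm:curved}]
Let $r_1\ne r_2$ be the two distances. In $\R^n$, let $m_i$ be the law of $r_iX$. Then $\hat m_i(z^2)=j_\nu(r_iz)$, where $\nu=n/2-1$ for the spherical dart and $\nu=n/2+\gamma$ for the others. In all cases $\nu\geq0$, so Theorem \ref{thm:bessel} and Lemma \ref{lem:once} give the hypothesis of Proposition \ref{prop:reduce}.

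In a curved space, let $m_i$ be uniform on the sphere of radius $r_i$, so that $\hat m_i(\mu)=\phi_\mu(r_i)$. The hypothesis follows from Theorem \ref{thm:mono} and Lemma \ref{lem:once} if $n\ge3$, and from Proposition \ref{prop:plane} if $n=2$.
\end{proof}

\section{Monotonicity in Euclidean space}\label{sec:flat}

Here we prove Theorem \ref{thm:bessel}. The oscillating part is handled by the following lemma.

\begin{lemma}\label{lem:unimodal}
If $h\ge0$ is integrable and nonincreasing on $(0,\infty)$, then $r^{-2}\int_0^\infty(\cos(rx)-1)h(x)\,dx$ is nondecreasing in $r>0$.
\end{lemma}

\begin{proof}
Since $h$ is a mixture of indicators of intervals $(0,a)$, it is enough to show that $(\sin t-t)/t^3$ is nondecreasing for $t>0$. Its derivative is $t^{-4}\big(t(2+\cos t)-3\sin t\big)$. This is nonnegative by the classical Cusa--Huygens inequality, which holds for all $t\ge0$ because
\[
\frac{d}{dt}\Big(t-\frac{3\sin t}{2+\cos t}\Big)=\frac{(1-\cos t)^2}{(2+\cos t)^2}\ge0.\qedhere
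\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bessel}]
We may assume that $z=e^{i\theta}$. Let $B,B'$ be independent copies of $B_\nu$. Gegenbauer's product formula \cite[\S11.41]{W} states that, for all complex $z_1,z_2$,
\[
j_\nu(z_1)j_\nu(z_2)=Ej_\nu\Big(\sqrt{z_1^2+z_2^2-2z_1z_2B'}\Big).
\]
The choice of square root is irrelevant since $j_\nu$ is even. Take $z_1=rz$ and $z_2=r\bar z$. The expression under the root is then real. It equals $r^2W$, where $W=2(\cos2\theta-B')$. With $Y=\sqrt{|W|}\,|B|$ we obtain
\begin{equation}\label{eq:split}
\frac{|j_\nu(rz)|^2-1}{r^2}
=E\Big[\frac{\cosh(rY)-1}{r^2};\,W<0\Big]+E\Big[\frac{\cos(rY)-1}{r^2};\,W>0\Big].
\end{equation}
The first term is nondecreasing. By Lemma \ref{lem:unimodal}, it remains to show that the measure $P(Y\in dx,\,W>0)$ has a nonincreasing density.

If $\nu\ge1/2$, this is clear. Indeed $|B|$ then has a nonincreasing density, and so does every mixture of its dilates.

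Now let $0\le\nu<1/2$ and put $b=2+2\cos2\theta\in[0,4]$. The density of $W$ is proportional to $\big((b-w)(w+4-b)\big)^{\nu-1/2}$ on $(b-4,b)$. The density we are after therefore vanishes for $x^2\ge b$, and for $x^2<b$ it is proportional to
\[
\int_{x^2}^b w^{-\nu}\big((w-x^2)(b-w)(w+4-b)\big)^{\nu-1/2}\,dw .
\]
The substitution $w=w_t(x):=(1-t)x^2+tb$ turns this into
\[
(b-x^2)^{2\nu}\int_0^1\big(t(1-t)\big)^{\nu-1/2}\,w_t(x)^{-\nu}\,\big(w_t(x)+4-b\big)^{\nu-1/2}\,dt .
\]
Since $w_t(x)$ increases with $x$ and $0\le\nu<1/2$, every factor is nonincreasing in $x$.
\end{proof}

This completes the proof of Theorem \ref{thm:flat}, and so of Delsarte's conjecture.

\section{Monotonicity in curved spaces}\label{sec:curved}

Here we prove Theorem \ref{thm:mono}. Throughout the section, $A$ is given by \eqref{eq:A} with $n\ge3$. Put
\[
U=\frac AV,\qquad\kappa=\frac G{G'}=GU,\qquad L_rF=F(0)-F(r)+\kappa(r)F'(r).
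\]
The derivative of $(F-F(0))/G$ at $r$ is a positive multiple of $L_rF$. So we must show that $L_r|\phi_\mu|^2\ge0$.

The idea is as follows. We first show that $L_r\phi_\mu\ge0$ for all real $\mu$. This makes $L_r$ a convolution square. We also show that $|\phi_\mu|^2$ is nonnegative on convolution squares, whatever the complex number $\mu$.

\subsection{Real eigenvalues}

\begin{lemma}\label{lem:coeff}
The functions $Q:=H^2/4+H'/2-2U'$ and $\kappa/\sqrt A$ are nonincreasing on $(0,\infty)$.
\end{lemma}

\begin{proof}
We have $H=(n-1-k)\coth r+2k\coth2r$. Hence $H'<0$, $H''>0$, and $rH(r)$ is increasing. Also $A(r)=\int_0^rHA\ge H(r)V(r)$, that is, $U\ge H$.

A computation gives
\[
\frac{H^2}4+\frac{H'}2=\rho^2+\frac{(n-1)(n-3)}{4\sinh^2r}-\frac{k(k-2)}{4\cosh^2r}.
\]
This is nonincreasing, because $(n-1)(n-3)\ge\max\{0,k(k-2)\}$ and $\cosh r/\sinh^3r\ge\sinh r/\cosh^3r$.

For the claim about $Q$ it now suffices to show that $U''>0$. This holds near $0$, where $U-n/r$ is smooth. From $U'=HU-U^2$ we get
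\begin{align*}
U''&=H'U+(H-2U)U',\\
U'''&=H''U+2U'(H'-U')+(H-2U)U''.
\end{align*}
At a zero of $U''$ the first identity gives $H'-U'=(U-H)U'/U$. The second then gives
\[
U'''=H''U+2(U')^2(U-H)/U>0 .
\]
This is impossible at a first zero, so $U''>0$ everywhere.

For the second claim, write
\[
\frac\kappa{\sqrt A}=\frac G{r^2}\cdot\frac{r^2\sqrt A}V .
\]
Since $rH(r)$ is increasing, $A(rt)/A(r)$ is nonincreasing in $r$ for $0<t<1$. Hence so is $G'(r)/r=\int_0^1A(rt)/A(r)\,dt$, which tends to $1/n$ as $r\to0$. It follows that $G/r^2$ is nonincreasing and that $U=1/G'\ge n/r$.

It remains to see that $V/(r^2\sqrt A)$ is nondecreasing. For $n\ge4$ its logarithmic derivative is
\[
U-\frac H2-\frac2r\ge\frac U2-\frac2r\ge\frac{n-4}{2r}\ge0 .
\]
For $n=3$ we have $k=0$, and
\[
\frac{4V}{r^2\sqrt A}=\frac{\sinh2r-2r}{r^2\sinh r}
=\frac{\sum_{l\ge0}2^{2l+3}r^{2l}/(2l+3)!}{\sum_{l\ge0}r^{2l}/(2l+1)!}.
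\]
The ratio $2^{2l+3}/((2l+2)(2l+3))$ of the coefficients increases with $l$, so the quotient increases with $r$.
\end{proof}

The next proof combines a Darboux transformation with Sturm's comparison of consecutive arches, as used by Makai \cite{M}.

\begin{proposition}\label{prop:real}
$L_r\phi_\mu\ge0$ for all $\mu\in\R$ and $r>0$.
\end{proposition}

\begin{proof}
We may assume that $\mu\ne0$. Write $\phi=\phi_\mu$, $N(r)=L_r\phi$ and $p=\mu\phi+U\phi'$. From \eqref{eq:ode}, $U'=HU-U^2$ and $\kappa'=1+\kappa(H-U)$ we find
\[
N'=-\kappa p,\qquad p'=\mu\phi'-Up,\qquad p''+Hp'+(\mu+2U')p=0 .
\]
Thus $w=-\sqrt A\,p$ satisfies
\begin{equation}\label{eq:w}
w''=(Q-\mu)w,\qquad N(r)=\int_0^r\frac\kappa{\sqrt A}\,w .
\end{equation}
Since $A\phi'=-\mu\int_0^rA\phi$, we have $p=\mu\big(\phi-V^{-1}\int_0^rA\phi\big)$. Near $0$, the function $\mu\phi$ is strictly decreasing. Hence $w(0+)=0$ and $w>0$ near $0$.

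Put $z_0=0$, and let $z_1<z_2<\cdots$ be the positive zeros of $w$, if there are any. They are simple. Fix $z=z_i$ with $i\geq1$, and let $w_\pm(t)=|w(z\pm t)|$. As long as $w_+$ and $w_-$ both stay positive,
\[
(w_+'w_--w_+w_-')'=\big(Q(z+t)-Q(z-t)\big)w_+w_-\le0 .
\]
So $w_+/w_-$ is nonincreasing there, and it tends to $1$ as $t\to0$. Since $w_-$ vanishes at $t=z_i-z_{i-1}$, it follows that $z_{i+1}$ exists, that $z_{i+1}-z_i\le z_i-z_{i-1}$, and that $w_+\le w_-$ on $[0,z_{i+1}-z_i]$.

In other words, each negative arch of $w$ is dominated by the reflection of the positive arch before it. The weight $\kappa/\sqrt A$ is positive and nonincreasing, so \eqref{eq:w} gives $N\ge0$.
\end{proof}

\subsection{The squared modulus is positive definite}

We need the \emph{addition formula}, in the following form. There are a probability space, an orthonormal sequence $\chi_0=1,\chi_1,\dots$ on it, and random variables $\Lambda_{s,t}\in[0,s+t]$ for $s,t\ge0$, none of which depends on $\mu$, such that for every $\mu\in\CC$
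\begin{equation}\label{eq:add}
\phi_\mu(\Lambda_{s,t})=\sum_{i\ge0}\gamma_i\,u_i(s)u_i(t)\,\chi_i\qquad\text{in }L^2 .
\end{equation}
Here the complex constants $\gamma_i$ and the continuous functions $u_i$ depend on $\mu$, with $\gamma_0=1$ and $u_0=\phi_\mu$.

In a Damek--Ricci space, $\phi_\mu$ is a Jacobi function with parameters $\alpha=n/2-1$ and $\beta=(k-1)/2$, so $\alpha>\beta>-1/2$. In this range \eqref{eq:add} is the addition formula of Flensted-Jensen and Koornwinder \cite{FK}; see also \cite[Section 8]{K}. Their probability space consists of the pairs $(\xi,\psi)\in[0,1]\times[0,\pi]$, with
\[
\cosh\Lambda_{s,t}=|\cosh s\cosh t+\xi e^{i\psi}\sinh s\sinh t| ,
\]
and the $u_i$ are associated Jacobi functions.

In $\HH^n$, \eqref{eq:add} comes from separation of variables. Let $\Lambda_{s,t}$ be the distance between two points at distances $s$ and $t$ from $o$, the first in a uniform direction and the second in a fixed one. Let $\chi_i$ be the normalized zonal spherical harmonics. As a function of $s$, the $i$th coefficient of $\phi_\mu(\Lambda_{s,t})$ solves the radial equation of degree $i$. The solutions of that equation which are bounded at $0$ form a line. The coefficient is also symmetric in $s$ and $t$, so it has the stated form.

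\begin{proposition}\label{prop:pd}
$\langle T*\bar T,|\phi_\mu|^2\rangle\ge0$ for every $T\in\mathcal R$ and every $\mu\in\CC$.
\end{proposition}

\begin{proof}
Let $x_s,y_t$ be independent uniform points on the spheres of radii $s,t$ about $o$. For every $\eta\in\CC$, (F1) and \eqref{eq:add} give
\[
E\phi_\eta(\dist(x_s,y_t))=\phi_\eta(s)\phi_\eta(t)=E\phi_\eta(\Lambda_{s,t}).
\]
By the injectivity in (F2), $\dist(x_s,y_t)$ has the same law as $\Lambda_{s,t}$. Parseval's identity applied to \eqref{eq:add} now yields
\[
E|\phi_\mu(\dist(x_s,y_t))|^2=\sum_i|\gamma_i|^2|u_i(s)|^2|u_i(t)|^2 .
\]
The terms are nonnegative and their sum is locally bounded, so we may integrate term by term. If $T$ is a smooth radial function with compact support, this gives
\begin{align*}
\langle T*\bar T,|\phi_\mu|^2\rangle
&=\iint|\phi_\mu(\dist(x,y))|^2\,T(x)\overline{T(y)}\,dx\,dy\\
&=\sum_i|\gamma_i|^2\,\Big|\int|u_i(\dist(o,x))|^2\,T(x)\,dx\Big|^2\ge0 .
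\end{align*}
For general $T$, apply this to $T*h_\epsilon$, where $h_\epsilon$ is a smooth radial approximate identity, and let $\epsilon\to0$.
\end{proof}

\subsection{Complex eigenvalues}

The remaining step is a factorization of Fej\'er--Riesz type.

\begin{proof}[Proof of Theorem \ref{thm:mono}]
Fix $r>0$. We regard $L=L_r$ as a nonzero element of $\mathcal R$ by letting it act on spherical averages. By (F2), $\hat L$ is entire and $|\hat L(\mu)|\le Ce^{C\sqrt{|\mu|}}$. By Proposition \ref{prop:real} it is nonnegative on $\R$. Its nonreal zeros therefore come in conjugate pairs, and its real zeros have even multiplicity. Since its order is less than $1$, Hadamard's theorem gives
\[
\hat L(\mu)=P(\mu)\overline{P(\bar\mu)},\qquad P(\mu)=c\mu^m\prod_{l\ge1}\Big(1-\frac\mu{\mu_l}\Big),
\]
with $0<|\mu_1|\le|\mu_2|\le\cdots$.

By Jensen's formula, $|\mu_l|\ge c'l^2$ for some $c'>0$. Hence $|P(\mu)|\le C'e^{C'\sqrt{|\mu|}}$. Moreover $|P|^2=\hat L$ on $\R$. So $P(\lambda^2+\rho^2)$ is even, of exponential type, and polynomially bounded for real $\lambda$. By (F2), $P=\hat T$ for some $T\in\mathcal R$.

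The transform of $\bar T$ is $\overline{P(\bar\mu)}$, and so $L=T*\bar T$. Proposition \ref{prop:pd} now gives $L_r|\phi_\mu|^2\ge0$ for all $\mu\in\CC$.
\end{proof}

\section{The hyperbolic plane}\label{sec:plane}

Here we prove Proposition \ref{prop:plane}. Like the treatment of the Euclidean plane in \cite{GHY}, the argument relies on asymptotics with explicit errors.

Write $\mu=1/4-s^2$ with $s=\sigma+i\tau$. Changing the sign of $s$ and conjugating if necessary, we may assume that $\sigma,\tau\ge0$. Then $\phi(r):=\phi_\mu(r)$ is the Legendre function $P_{s-1/2}(\cosh r)$. We use two classical representations \cite[Sections 2 and 5]{K}. The first is Mehler's formula
\begin{equation}\label{eq:mehler}
\phi(r)=\frac2\pi\int_0^r\frac{\cosh(st)\,dt}{\sqrt{2\cosh r-2\cosh t}} .
\end{equation}
The second, valid for $\tau\ne0$, is $\phi=T_++T_-$, where
\begin{equation}\label{eq:conn}
T_\pm(r)=C(\pm s)\,e^{(\pm s-1/2)r}\,{}_2F_1\big(\tfrac12,\tfrac12\mp s;1\mp s;e^{-2r}\big)
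\end{equation}
and $C(s)=\Gamma(s)/(\sqrt\pi\,\Gamma(s+\frac12))$.

\begin{lemma}\label{lem:far}
If $\mu\ne0$, $r>0$ and $\phi(r)=1$, then $\sigma>1/2$ and $\tau r>2\pi$.
\end{lemma}

\begin{proof}
The right side of \eqref{eq:mehler} equals $1$ for $s=1/2$. Also $|\cosh(st)|\le\cosh(\sigma t)$, with strict inequality for almost every $t$ if $\tau>0$. Since $s\ne1/2$, we get $|\phi(r)|<1$ when $\sigma\le1/2$. So $\sigma>1/2$. Then $\tau>0$, as otherwise $\phi(r)>1$.

Put $\theta=\tau r$. Substituting $v=\tau t$ in \eqref{eq:mehler}, we get
\[
\re\phi(r)=\int_0^\theta a(v)\cos v\,dv,\qquad\im\phi(r)=\int_0^\theta b(v)\,v\sin v\,dv,
\]
with $a$ and $b$ positive and increasing. If $\theta\le\pi$, then $\im\phi(r)>0$. If $\pi<\theta\le3\pi/2$, then $\re\phi(r)\le a(\pi/2)\sin\theta<0$. If $3\pi/2<\theta\le2\pi$, then $\im\phi(r)\le b(\pi)(\sin\theta-\theta\cos\theta)<0$. Hence $\theta>2\pi$.
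\end{proof}

\begin{lemma}\label{lem:up}
If $\sigma>1/2$, $\tau r>2\pi$ and $|\phi(r)|=1$, then $\re(\phi'(r)/\phi(r))>0$.
\end{lemma}

\begin{proof}
We will show that $\phi'/\phi$ is close to $s-1/2$, and that $\sigma-1/2$ exceeds the error. Put
\[
q=e^{-2r},\qquad x=\frac q{1-q},\qquad y=\frac1{1+r^2/7},\qquad
t_\pm=\frac{|C(\pm s)|e^{\pm\sigma r}}{\sqrt{2\sinh r}} .
\]
We have $\coth(\pi\tau)\le(1+(\pi\tau)^{-2})^{1/2}\le1+r^2/42$ and $\sinh r\ge r(1+r^2/7)(1+r^2/42)$. Hence
\begin{equation}\label{eq:y}
\frac{r\coth(\pi\tau)}{\sinh r}\le y,\qquad\coth(\pi\tau)\le e^r,\qquad rx\le\tfrac12e^{-r}y .
\end{equation}

\emph{Step 1: the constants.} The reflection formula and Euler's product for $\Gamma$ give
\[
C(s)C(-s)=-\frac{\cot\pi s}{\pi s},\qquad
\frac1{\pi sC(s)^2}=\prod_{l\ge1}\Big(1-\frac1{4(s-\frac12+l)^2}\Big).
\]
Since $|s-\frac12+l|\ge l$, the modulus of the product lies between $2/\pi$ and $\frac2\pi\sinh\frac\pi2<1.5$. Using $|\cot\pi s|\le\coth(\pi\tau)$ and \eqref{eq:y}, we obtain
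\begin{equation}\label{eq:t}
|C(s)|^2\le\frac1{2|s|},\qquad t_-\le1.5\,t_+,\qquad t_+t_-\le\frac y{2\pi|s|r}\le0.026\,y .
\end{equation}

\emph{Step 2: the series.} The hypergeometric functions in \eqref{eq:conn} equal $(1-q)^{-1/2}\sum_lp_lb_l^\pm$, where
\[
p_l=(1-q)^{1/2}\frac{(1/2)_l}{l!}q^l,\qquad b_l^\pm=\prod_{j=1}^l\Big(1+\frac1{2(\pm s-j)}\Big).
\]
The $p_l$ sum to $1$. Put $\epsilon=1/(2\tau)<r/(4\pi)$. Then $|b_l^-|\le1$ and $|b_l^+-1|\le(1+\epsilon)^l-1$. By \eqref{eq:y}, $\epsilon x\le0.04\,y$ and $r(1+\epsilon)x\le y/2$. The binomial series gives $2\sum_llp_l=x$ and
\[
\sum_lp_l(1+\epsilon)^l=(1-\epsilon x)^{-1/2},\qquad
2\sum_llp_l(1+\epsilon)^l=\frac{(1+\epsilon)x}{(1-\epsilon x)^{3/2}} .
\]
We apply these to \eqref{eq:conn} and to its termwise derivative in $r$, and find
\begin{align}
\big||T_+|-t_+\big|&\le0.021\,y\,t_+,& |T_-|&\le t_-,\label{eq:size}\\
r\big|T_+'-(s-\tfrac12)T_+\big|&\le0.54\,y\,t_+,& r\big|T_-'+(s+\tfrac12)T_-\big|&\le0.5\,y\,t_- .\label{eq:der}
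\end{align}

\emph{Step 3: the error.} Since $|\phi(r)|=1$, \eqref{eq:size} gives $1\le1.021\,t_++t_-$. By \eqref{eq:t}, $t_-^2\le1.5\,t_+t_-<0.04$. We deduce in turn that $t_+>0.78$, that $t_-<0.034$, and that $t_+>0.94$. Using \eqref{eq:t} and \eqref{eq:size} once more,
\[
|s|r\,t_-\le0.17\,y,\qquad t_-\le0.03\,y,\qquad
e^{-0.06y}\le\frac{1-0.03\,y}{1+0.021\,y}\le t_+\le1.06 .
\]
By \eqref{eq:der},
\begin{equation}\label{eq:err}
r\big|\phi'-(s-\tfrac12)\phi\big|\le0.54\,y\,t_++0.5\,y\,t_-+2|s|r\,t_-\le0.93\,y .
\end{equation}

\emph{Step 4: the main term.} By \eqref{eq:t}, $t_+^2\le e^{(2\sigma-1)r}/(2|s|(1-q))$. Hence
\begin{equation}\label{eq:main}
(\sigma-\tfrac12)r\ge D-0.06\,y,\qquad\text{where }D:=\tfrac12\log\big(2|s|(1-q)\big).
\end{equation}
We claim that $D\ge y$. If $r\le3/2$, then
\[
2|s|(1-q)\ge4\pi\,\frac{1-e^{-2r}}r\ge4\pi\,\frac{1-e^{-3}}{3/2}>e^2,
\]
so $D>1\ge y$. If $r>3/2$, then $y<0.8$ and
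\[
4|s|^2\ge1+\frac{154}{r^2}=\frac{1+21y}{1-y}.
\]
By concavity, $\log(1+21y)\ge3.5\,y$ on $[0,0.8]$, and so $\log(4|s|^2)\ge4.5\,y$. Also $\log(1-q)\ge-x\ge-0.08\,y$ by \eqref{eq:y}. Thus $D\ge1.125\,y-0.04\,y\ge y$, as claimed.

Finally, \eqref{eq:err} and \eqref{eq:main} give $r\re(\phi'/\phi)\ge0.94\,y-0.93\,y>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:plane}]
If there is a solution, then by Lemma \ref{lem:far} we have $\sigma>1/2$, and all solutions lie in $(2\pi/\tau,\infty)$. By Lemma \ref{lem:up}, the function $|\phi|^2-1$ has a positive derivative at each of its zeros in this interval. It therefore has at most one zero there.
\end{proof}

This completes the proof of Theorem \ref{thm:curved}.

\section{Questions}\label{sec:q}

\begin{question}
Does Theorem \ref{thm:mono} hold in $\HH^2$?
\end{question}

\begin{question}
Is Theorem \ref{thm:curved} true for averages over balls instead of spheres?
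\end{question}

\begin{question}
Can Theorem \ref{thm:mono} be proved from the differential equation \eqref{eq:ode} alone, without an addition formula?
\end{question}

\begin{question}
For which bounded rotation invariant darts in $\R^n$ does fairness at any two distances imply harmonicity?
\end{question}

\end{document}
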